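# An exponential improvement of the upper bound in Borsuk's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $n$, every set of diameter 1 in $\mathbb R^n$ can be partitioned into at most $e^{n/7}<1.1536^n$ sets of smaller diameter. The previous best bound, $(\sqrt{3/2}+o(1))^n=(1.2247\ldots+o(1))^n$, dates from 1988, and Kalai posed the problem of lowering its base. The method also gives exponential improvements of Schramm's bounds on the illumination number and the volume of bodies of constant width.

## 1. Introduction

Let $b(n)$ be the least $m$ such that every set of diameter 1 in $\mathbb R^n$ can be partitioned into $m$ sets of smaller diameter. Borsuk asked whether $b(n)=n+1$. Kahn and Kalai [10] showed that $b(n)\ge1.2^{\sqrt n}$ for large $n$. The best known asymptotic upper bound is
$$b(n)\le\big(\sqrt{3/2}+o(1)\big)^n.$$
It was proved by Schramm [15] and, differently, by Bourgain and Lindenstrauss [7]. It is still the bound quoted in October and November 2026 [1, 5]. Tolmachev's recent bounds [17] are better in small dimensions but have a larger base.

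Kalai's survey [11, §3.1] poses the following problem: *prove that $b(n)\le C^n$ for some $C<\sqrt{3/2}$.* We solve this asymptotic problem.

**Theorem 1.** There is an absolute constant $\varepsilon>0$ such that, for all large $n$, every set of diameter 1 in $\mathbb R^n$ can be partitioned into at most $e^{n/7}$ sets of diameter at most $1-\varepsilon$. In particular,
$$b(n)\le e^{n/7}<1.1536^n<(4/3)^{n/2}.$$

Schramm observed that the base $\sqrt{4/3}$ would follow if caps were asymptotically the smallest spherical sets of constant width [11, §3.2]. They are not [9], but Theorem 1 nevertheless passes this base. Also, some sets of diameter 1 need $(1.1602\ldots-o(1))^n$ *balls* of diameter 1 to cover them [3]. So $b(n)$ is exponentially smaller than Grünbaum's ball-covering number.

A direction $v$ *illuminates* a boundary point $x$ of a convex body $K$ if $x+tv\in\operatorname{int}K$ for some $t>0$. Schramm [15] showed that $(\sqrt{3/2}+o(1))^n$ directions illuminate the whole boundary of any body of constant width.

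**Theorem 2.** For all large $n$, every body of constant width in $\mathbb R^n$ can be illuminated by at most $e^{n/6}<1.1814^n$ directions.

Let $\kappa_n$ be the volume of the unit ball. Schramm [16] proved that bodies of constant width 2 have volume at least $(\sqrt3-1+o(1))^n\kappa_n$, where $\sqrt3-1=0.732\ldots$. For large $n$ there are such bodies of volume less than $0.891^n\kappa_n$ [2].

**Theorem 3.** For all large $n$, every body of constant width 2 in $\mathbb R^n$ has volume at least $0.856^n\kappa_n$.

### Method and credit

The starting point is Nishioka's approach to the three-dimensional Blaschke–Lebesgue problem [14]. He integrates the pointwise constraint imposed by constant width and diagonalizes the resulting quadratic forms by spherical harmonics. Parity and a spectral gap then give a Lagrange dual bound.

We apply this scheme to Hermite expansions of random points in a set of diameter 1. Inequality (5) below is a finite-difference, Gaussian form of his integrated curvature bound. It gives Theorems 2 and 3. Theorem 1 needs a stronger dual bound, for two consecutive steps of a random walk along near-diameters.

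The use of random directions is Schramm's [15]. Lemma 4 is a dual form of the Boué–Dupuis formula [6]; a similar martingale duality appears in [13]. Two-step walks were used by Arora, Chlamtac and Charikar [4] to improve Gaussian rounding in graph colouring. We use standard facts about Wiener chaos [12], Girsanov's theorem, and the Brunn–Minkowski inequality.

## 2. Gaussian tools

Let $B$ be a standard Brownian motion in $\mathbb R^n$ on $[0,1]$. Put $G=B_1$, and let $\gamma$ be its law. The bridge $W=(B_s-sG)_{s\le1}$ is independent of $G$. For random vectors write $\langle X,Y\rangle=\mathbb E\,X\cdot Y$ and $\|X\|^2=\langle X,X\rangle$.

We consider bounded random vectors $X$ that are functions of $(\omega,B)$. Here $\omega$ is independent of $B$ and takes finitely many values; it may be constant. Let $\mathbb E_s$ denote conditional expectation given $\omega$ and $B|_{[0,s]}$. Define
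$$f(X)=\frac{\langle X,G\rangle}{\sqrt n},\qquad Q(X)=\int_0^1\|\mathbb E_sX\|^2\,ds .$$

### Duality

**Lemma 4.** Let $A\subset\mathbb R^n$ be finite and nonempty, let $c:A\to\mathbb R$, and put $H(v)=\max_{a\in A}(a\cdot v+c(a))$. There is a measurable function $\xi$ of $B$, with values in $A$, such that
$$-\log\mathbb Ee^{-H(G)}\le\mathbb E[\xi\cdot G+c(\xi)]-\tfrac12Q(\xi).$$

*Proof.* Consider random probability vectors $(\theta_a)_{a\in A}$ that are functions of $B$. They form a weakly compact convex subset of $L^2$. With $\xi=\sum_a\theta_aa$, the functional
$$\mathbb E\sum_a\theta_a\big(a\cdot G+c(a)\big)-\tfrac12Q(\xi)$$
is concave and continuous, so it has a maximizer $\theta$.

Put $\xi_s=\mathbb E_s\xi$ and $Z=G-\int_0^1\xi_s\,ds$. Differentiating towards any competitor $\theta'$ gives
$$\mathbb E\sum_a(\theta'_a-\theta_a)\big(a\cdot Z+c(a)\big)\le0 .$$
Hence $\theta$ is almost surely supported on the maximizers of $a\cdot Z+c(a)$.

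The drift $\xi_s$ is bounded and adapted, so $Z$ has a density by Girsanov's theorem. The maximizer $a$ is therefore almost surely unique. Thus $\xi\in A$ and $H(Z)=\xi\cdot Z+c(\xi)$, and so
$$\mathbb EH(Z)=\mathbb E[\xi\cdot G+c(\xi)]-Q(\xi).$$
Finally, by Girsanov's theorem and Jensen's inequality,
$$\mathbb Ee^{-H(G)}=\mathbb E\exp\Big(-H(Z)+\int_0^1\xi_s\cdot dB_s-\tfrac12\int_0^1|\xi_s|^2ds\Big)\ge e^{-\mathbb EH(Z)-Q(\xi)/2}.\qquad\square$$

For finite nonempty $A$ and $t\ge0$, put
$$h_A(v)=\max_{a\in A}a\cdot v,\qquad\phi_A(t)=\log\mathbb Ee^{-th_A(G)} .$$
For each $\tau>0$, Lemma 4 applied to $\tau\sqrt n\,A$ gives an $A$-valued $\xi$ with
$$-\frac1n\phi_A(\tau\sqrt n)\le\tau f(\xi)-\frac{\tau^2}2Q(\xi).\tag{1}$$

### From the Laplace transform to the measure of a cone

Call a finite nonempty set $A$ *admissible* if $\operatorname{diam}A\le1$ and $0.9\le|a|\le1$ for all $a\in A$. Fix
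$$\delta=10^{-4},\qquad\mathcal T=\delta\mathbb Z\cap(0,64].$$

**Lemma 5.** Let $A$ be admissible, $c>0$, and $0\le m\le\sqrt n-2$. If $\phi_A(\tau\sqrt n)\ge-cn$ for all $\tau\in\mathcal T$, then
$$\gamma\{h_A<-m\}\ge\tfrac34\exp\big(-(c+\delta)n-64(m+4)\sqrt n\big).$$

*Proof.* Write $h=h_A$ and $\phi=\phi_A$. The function $\phi$ is smooth and convex, with $\phi(0)=0$ and $\phi'(0)=-\mathbb Eh(G)\in[-\sqrt n,0]$.

Any $a,a'\in A$ satisfy $a\cdot a'\ge(2\cdot0.81-1)/2>1/4$. So the unit vector $e=-a/|a|$ has $h(e)\le-1/4$. Translating the Gaussian by $te/4$ and using Jensen's inequality gives
$$\phi(t)\ge-t\,\mathbb Eh(G+te/4)-t^2/32\ge-t\sqrt n+t^2/32 .$$
Therefore $\phi'(t)\ge\phi(t)/t\ge t/32-\sqrt n$, and there is $t\in(0,64\sqrt n]$ with $\phi'(t)=m+2$. On $[0,t]$ we have $|\phi'|\le\sqrt n$. Rounding $t/\sqrt n$ down to a multiple of $\delta$ shows that $\phi(t)\ge-(c+\delta)n$.

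Under the probability measure $e^{-th-\phi(t)}\gamma$, the mean of $h$ is $-m-2$. This measure has a log-concave density with respect to $\gamma$. By the Brascamp–Lieb inequality [8], every 1-Lipschitz function, and in particular $h$, has variance at most 1 under it. By Chebyshev's inequality it gives mass at least $3/4$ to $\{-m-4<h<-m\}$. The $\gamma$-measure of this set is thus at least $\frac34e^{\phi(t)-t(m+4)}$. $\square$

### Spectral decomposition

Decompose $X=P+R+D$, where
$$P=\mathbb E[X\mid G],\qquad R=\mathbb E[X\mid\omega,G]-P,\qquad D=X-\mathbb E[X\mid\omega,G].$$
Let $P_k,R_k,D_k$ be the components of Hermite degree $k$ in $G$, with $(\omega,W)$ held fixed. Let $p_k,r_k,d_k$ be their squared norms. All these components are orthogonal, so
$$\|X\|^2=\sum_{k\ge0}(p_k+r_k+d_k),\qquad p_0=|\mathbb EX|^2,\qquad f(X)^2\le p_1 .$$

**Lemma 6.** Let $\mu_1\ge\mu_2\ge\dots>0$. Put $\nu_0=1$ and
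$$\nu_k=\Big(\int_0^1\frac{ks^{k-1}}{1+\mu_k-s}\,ds\Big)^{-1}-\mu_k\qquad(k\ge1).$$
Then
$$Q(X)\ge\sum_{k\ge0}\big[\nu_k(p_k+r_k)-\mu_{k+1}d_k\big],\tag{2}$$
and
$$\nu_k\ge\Big(k+1+\frac{k}{(k+2)\mu_k}\Big)^{-1}\qquad(k\ge1).\tag{3}$$

*Proof.* Expand $X$ in Wiener chaos with respect to $B$, with $\omega$ fixed. The component of order 0 contributes $p_0+r_0$ to $Q(X)$.

Let $F_\ell$ be the symmetric kernel of order $\ell\ge1$. Regard it as a function on $[0,1]^\ell$ with values in the Hilbert space of tensor-valued functions of $\omega$. Normalize it so that its $L^2$ norm is the norm of the component it represents.

The operator $\mathbb E_s$ multiplies $F_\ell$ by the indicator of $\{\max_it_i\le s\}$. So this component contributes $\int w|F_\ell|^2$ to $Q(X)$, where $w=1-\max_it_i$. Conditioning on $(\omega,G)$ replaces $F_\ell$ by its average $\bar F_\ell$ over the cube. Thus $|\bar F_\ell|^2=p_\ell+r_\ell$, and $F_\ell-\bar F_\ell$ is the kernel of order $\ell$ of $D$.

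By Cauchy–Schwarz,
$$|\bar F_\ell|^2\le\int\frac1{\mu_\ell+w}\cdot\int(\mu_\ell+w)|F_\ell|^2.$$
Since $\max_it_i$ has density $\ell s^{\ell-1}$, this rearranges to
$$\int w|F_\ell|^2\ge\nu_\ell|\bar F_\ell|^2-\mu_\ell\int|F_\ell-\bar F_\ell|^2 .$$
The vector $D_k$ has degree $k$ in $G$ and mean zero in $W$. It therefore involves only chaoses of order $\ell\ge k+1$, for which $\mu_\ell\le\mu_{k+1}$. Summing over $\ell$ proves (2).

For (3), note that on $[0,1]^k$ the function $w$ has mean $m=1/(k+1)$ and variance $\sigma^2=m^2k/(k+2)$. Put $y=\int w/(\mu_k+w)$. Then $\nu_k=\mu_ky/(1-y)$, and Cauchy–Schwarz gives $y\ge m^2/(\mu_km+m^2+\sigma^2)$. Hence $\nu_k\ge\mu_km^2/(\mu_km+\sigma^2)$, which is (3). $\square$

We also need the Hermite addition formula, which is the binomial theorem for Wick polynomials. Let $G_0,G,G'$ be independent standard Gaussian vectors, and let $F$ have pure Hermite degree $k$. For $\alpha^2+\beta^2\le1$, put
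$$G_{\alpha,\beta}=\alpha G_0+\beta G+\sqrt{1-\alpha^2-\beta^2}\,G'.$$
Then
$$\mathbb E[F(G_{\alpha,\beta})\mid G_0,G]=\sum_{j=0}^k\alpha^{k-j}\beta^jF^{[j]},\qquad\|F^{[j]}\|^2=\binom kj\|F\|^2.\tag{4}$$
Here $F^{[j]}$ has degree $k-j$ in $G_0$ and degree $j$ in $G$. It depends linearly on $F$ and does not depend on $\alpha,\beta$. Moreover $F^{[0]}=F(G_0)$ and $F^{[k]}=F(G)$.

## 3. One step: proofs of Theorems 2 and 3

In this section $\omega$ is constant, so $r_k=0$. Suppose that $X=\Psi(W,G)$ takes values in a set of diameter at most $\Delta$. Put
$$V=\|X\|^2-p_0=\sum_{k\ge1}p_k+\sum_{k\ge0}d_k.$$
For $0\le\rho\le1$, let $X'=\Psi(W',G_{0,-\rho})$, where $W'$ is an independent bridge. Then $X'$ has the law of $X$, and (4) gives $\langle X,X'\rangle=\sum_{k\ge0}(-\rho)^kp_k$. Integrating $|X-X'|^2\le\Delta^2$ yields
$$V\le\frac{\Delta^2}2+\sum_{k\ge1}(-\rho)^kp_k.\tag{5}$$

**Proposition 7.**

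(a) If $\Delta=1$, then $Q(X)\ge3.02\,f(X)^2-(1-\|X\|^2)$.

(b) If $\Delta=2$, then $\|X\|^2-Q(X)\le\frac52-\frac75f(X)^2$.

*Proof.* (a) Take all $\mu_k=1$ and $\rho=4/5$. By (2) and then (5),
$$Q(X)+1-\|X\|^2\ge1-2V+\sum_{k\ge1}(1+\nu_k)p_k\ge\sum_{k\ge1}\big(1+\nu_k-2(-\tfrac45)^k\big)p_k .$$
By (3), $\nu_1\ge3/7$ and $\nu_2\ge2/7$. The coefficient of $p_1$ is at least $10/7+8/5>3.02$. That of $p_2$ is at least $9/7-32/25>0$. The others are positive because $2(4/5)^4<1$.

(b) Take all $\mu_k=1/4$ and $\rho=5/8$. In the same way,
$$\|X\|^2-Q(X)\le\tfrac54V-\sum_{k\ge1}(\nu_k+\tfrac14)p_k\le\tfrac52-\sum_{k\ge1}\big(\nu_k+\tfrac14-\tfrac54(-\tfrac58)^k\big)p_k .$$
In the last sum, the coefficient of $p_1$ is $1/\log5+25/32>7/5$. That of $p_2$ is $(\frac52\log5-2)^{-1}-125/256>0$. The others are positive because $\frac54(\frac58)^4<\frac14$. $\square$

**Proof of Theorem 2.** Let $K$ have constant width 1. Let $S$ be a maximal $1/n$-separated subset of $K$, so that $|S|\le(2n+1)^n$. For $y\in S$ put
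$$A_y=\{y'-y:\ y'\in S,\ |y'-y|\ge1-2/n\}.$$
For large $n$, each nonempty $A_y$ is admissible. By (1) and Proposition 7(a), for all $\tau\in\mathcal T$ and large $n$,
$$-\frac1n\phi_{A_y}(\tau\sqrt n)\le\frac1{6.04}+\frac{2\tau^2}n\le\frac1{6.03}.$$
Apply Lemma 5 with $m=2$, and use $\gamma\{|v|>n\}\le e^{-(n-\sqrt n)^2/2}$. It follows that
$$\Gamma_y=\{v:\ h_{A_y}(v)<-2,\ |v|\le n\}$$
has Gaussian measure at least $q=e^{-n/6.01}$ for large $n$.

Take $\lceil q^{-1}(1+\log|S|)\rceil$ independent Gaussian vectors. For large $n$ this number is at most $e^{n/6}$. By the union bound, with positive probability they meet every $\Gamma_y$ with $A_y\ne\emptyset$.

Let $x\in\partial K$, and choose $y\in S$ within $1/n$ of $x$. If $u$ is an outer unit normal at $x$, then $x-u\in K$ by constant width. So $-u$ is within $2/n$ of a point of $A_y$. Hence each $v\in\Gamma_y$ satisfies $(-v)\cdot u<0$ for every outer unit normal $u$ at $x$. This means that $-v$ illuminates $x$. $\square$

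**Proof of Theorem 3.** A body $K$ of constant width 2 is the intersection of the balls of radius 2 centred at its points. For a finite nonempty $S\subset K$, put $H(y)=\max_{x\in S}|y-x|^2$ and $K_S=\{H\le4\}$. Then $\operatorname{Vol}K=\inf_S\operatorname{Vol}K_S$.

For $t>0$,
$$\int e^{-tH(y)}dy=(\pi/t)^{n/2}\,\mathbb E\exp\Big(-\max_{x\in S}\big(\sqrt{2t}\,x\cdot G+t|x|^2\big)\Big).$$
By Lemma 4 and Proposition 7(b), for some $S$-valued $X$, minus the logarithm of the last expectation is at most
$$\sqrt{2tn}\,f(X)+t\big(\|X\|^2-Q(X)\big)\le\sqrt{2tn}\,f(X)+\tfrac52t-\tfrac75tf(X)^2\le\tfrac52t+\tfrac5{14}n .$$

By Brunn–Minkowski, $s\mapsto\log\operatorname{Vol}\{H\le s\}$ is concave. It is nondecreasing, and finite near $s=4$. Let $\lambda\ge0$ be a supergradient at 4, and take $t=\lambda+1$. Then
$$\int e^{-tH}=t\int_0^\infty e^{-ts}\operatorname{Vol}\{H\le s\}\,ds\le te^{4-4t}\operatorname{Vol}K_S .$$
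Combining the two bounds, and then minimizing over $t>0$, gives
$$\operatorname{Vol}K_S\ge\pi^{n/2}e^{-4-5n/14}\,t^{-n/2-1}e^{3t/2}\ge\pi^{n/2}e^{-4-5n/14}\Big(\frac{3e}{n+2}\Big)^{n/2+1}.$$
Since $\kappa_n^{1/n}\sim\sqrt{2\pi e/n}$ and $\sqrt{3/2}\,e^{-5/14}=0.8569\ldots$, the theorem follows. $\square$

## 4. Two steps

The constant 3.02 improves when the random vector is the increment of a stationary Markov chain.

**Proposition 8.** Let $\Omega$ be finite, and let $x:\Omega\to\mathbb R^n$ have image of diameter at most 1. Let $T$ be a measurable map that assigns an element of $\Omega$ to an element of $\Omega$ and a Brownian path. Let $\omega\in\Omega$ be independent of $B$, and suppose that $T(\omega,B)$ has the same law as $\omega$. Then $\xi=x(T(\omega,B))-x(\omega)$ satisfies
$$Q(\xi)\ge3.506\,f(\xi)^2-3\eta,\qquad\text{where }\eta=1-\|\xi\|^2 .$$

*Proof.* Translate so that $\mathbb Ex(\omega)=0$. Write $X=x(T(\omega,B))=\Psi(\omega,W,G)$ and $Y=x(\omega)$. The quantities $p_k,r_k,d_k$ refer to $X$. Thus $p_0=0$ and $f(\xi)^2=f(X)^2\le p_1$.

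By stationarity we may realize $\omega$ as $T(\omega_0,B^0)$, where $(\omega_0,B^0)$ has the law of $(\omega,B)$ and is independent of $B$. Let $W_0$ and $G_0$ be the bridge and endpoint of $B^0$. Then $Y=\Psi(\omega_0,W_0,G_0)$.

**Step 1: two constraints.** Let $(\omega',W',G')$ be a copy of $(\omega,W,G)$ independent of everything above. Put
$$Y'=\Psi(\omega_0,W_0,G_{0.8,\,-0.4}),\qquad Y''=\Psi(\omega',W',G_{-0.34,\,-0.68}).$$
Both have the law of $Y$, and both are within distance 1 of $X$. Hence
$$\langle X,Y'-Y\rangle=\tfrac12\big(\|X-Y\|^2-\|X-Y'\|^2\big)\ge-\eta/2,$$
and likewise for $Y''$. Add these two inequalities with multipliers $2.75$ and $1.5$. With
$$\Theta=2.75\,Y'+1.5\,Y''-2.25\,Y,$$
we get $2\langle X,Y\rangle\le\langle X,\Theta\rangle+3\eta$, because $\eta\ge0$. Since $\mathbb E_sY=Y$ and $\|Y\|=\|X\|$,
$$Q(\xi)=Q(X)+\|X\|^2-2\langle X,Y\rangle\ge Q(X)+\|X\|^2-\langle X,\Theta\rangle-3\eta.\tag{6}$$

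**Step 2: diagonalization.** The vector $\Theta$ does not involve $W$, and $X$ does not involve $(\omega',W',G')$. So in $\langle X,\Theta\rangle$ we may replace both vectors by their conditional expectations given $(\omega_0,W_0,G_0,G)$. By (4), these are
$$\bar X=\sum_j\big(P_j(G)+R_j(\omega,G)\big),\qquad\bar\Theta=\sum_k\sum_{j\le k}\Big(c_{kj}P_k^{[j]}+e_{kj}(R_k+D_k)^{[j]}\Big).$$
In $\bar\Theta$, the function $R_k+D_k$ is taken with parameters $(\omega_0,W_0)$, and
$$e_{kj}=2.75\,(0.8)^{k-j}(-0.4)^j-2.25\cdot\mathbf 1_{j=0},\qquad c_{kj}=e_{kj}+1.5\,(-0.34)^{k-j}(-0.68)^j .$$

The terms of $\bar\Theta$ are mutually orthogonal. Indeed, different pairs $(k,j)$ give different bidegrees in $(G_0,G)$, and $(R_k+D_k)^{[j]}$ has mean zero in $(\omega_0,W_0)$. In particular, $\langle P_j(G),\bar\Theta\rangle=c_{jj}p_j$.

The vector $R_j(\omega,G)$ has degree $j$ in $G$, and it is orthogonal to $P_j^{[j]}=P_j(G)$. So for any $u_j>0$,
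$$\langle R_j(\omega,G),\bar\Theta\rangle\le\frac{r_j}{4u_j}+u_j\sum_{k>j}\binom kjc_{kj}^2\,p_k+u_j\sum_{k\ge j}\binom kje_{kj}^2\,(r_k+d_k).$$
Define
$$E_k=\sum_{j\le k}\binom kju_je_{kj}^2,\qquad C_k=c_{kk}+\sum_{j<k}\binom kju_jc_{kj}^2 .$$
Summing over $j$, and using (2) and (6), we obtain
$$Q(\xi)+3\eta\ge\sum_{k\ge1}(1+\nu_k-C_k)\,p_k+\sum_{k\ge0}\Big(1+\nu_k-E_k-\frac1{4u_k}\Big)r_k+\sum_{k\ge0}(1-\mu_{k+1}-E_k)\,d_k.\tag{7}$$
With the choices below all coefficients are bounded, so these sums converge.

**Step 3: the coefficients.** Take $u_0=0.128$ and $u_j=0.215\,j$ for $j\ge1$. Take
$$\mu_1=0.968,\quad\mu_2=0.739,\quad\mu_3=\mu_4=0.4,\quad\mu_k=0.15\ \ (k\ge5).$$
The identity $\sum_jj\binom kja^{k-j}b^j=kb(a+b)^{k-1}$ gives
$$E_k=0.128\,(2.25-2.75\cdot0.8^k)^2+0.26015\,k\,0.8^{k-1}.$$
Next, $C_1=-2.12+0.128\cdot0.56^2$. For $k\ge2$ we have $c_{kk}=2.75(-0.4)^k+1.5(-0.68)^k$ and
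$$\begin{aligned}C_k={}&c_{kk}+0.128\,\big(2.25-2.75\cdot0.8^k-1.5(-0.34)^k\big)^2\\&+0.215\,k\,\big(1.21\cdot0.8^{k-1}+1.0404\cdot0.578^{k-1}-c_{kk}^2\big).\end{aligned}$$
The last bracket has no cross term because $(0.8,-0.4)$ is orthogonal to $(-0.34,-0.68)$.

In the following table, the three middle columns are upper bounds. The last column is a lower bound, obtained from (3).

| $k$ | $E_k$ | $E_k+\frac1{4u_k}$ | $C_k$ | $1+\nu_k$ |
|---|---|---|---|---|
| 0 | 0.032 | 1.986 | not used | 2 |
| 1 | 0.261 | 1.424 | −2.0798 | 1.4265 |
| 2 | 0.447 | 1.029 | 1.269 | 1.271 |
| 3 | 0.591 | 0.978 | −0.090 | 1.181 |
| 4 | 0.695 | 0.986 | 1.122 | 1.150 |
| 5 | 0.766 | 0.999 | 0.582 | 1.092 |
| 6 | 0.811 | 1.005 | 1.024 | 1.083 |
| 7 | 0.836 | 1.002 | 0.773 | 1.075 |
| 8 | 0.846 | 0.992 | 0.947 | 1.069 |
| $\ge9$ | 0.846 | 0.976 | 0.926 | 1 |

The rows $k\le8$ are direct substitutions. For the last row, write
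$$E_k=0.648+(0.3251875\,k-1.584)\,0.8^k+0.968\cdot0.64^k .$$
Both nonconstant terms decrease along the integers $k\ge9$. Hence $E_k\le E_9<0.846$ for these $k$, while $1/(4u_k)<0.13$. With $z_k=1.5\cdot0.34^k$, we also have
$$C_k-E_k\le|c_{kk}|+0.128\,(4.5z_k+z_k^2)+0.224\,k\,0.578^{k-1}.$$
The right side decreases for $k\ge9$ and is less than $0.08$ at $k=9$. This proves the last row.

The table shows that every coefficient in (7) is nonnegative. The coefficient of $p_1$ is at least $1.4265+2.0798>3.506$. $\square$

## 5. Proof of Theorem 1

Put $c=1/7.01$. Fix $\varepsilon\in(0,1/30)$ small enough, and an integer $L$ large enough, that
$$c-\frac{c+64^2/2}{L+1}>\frac1{7.012}+\frac32\cdot64^2\Big(6\varepsilon+\frac1{L+1}\Big).\tag{8}$$
These are absolute constants.

Let $K\subset\mathbb R^n$ have diameter 1. Let $S$ be a maximal $\varepsilon$-separated subset of $K$, so that $|S|\le(1+2/\varepsilon)^n$. Join $y,y'\in S$ by an edge when $|y-y'|\ge1-3\varepsilon$.

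Given a proper colouring of this graph, give each point of $K$ the colour of a point of $S$ within distance $\varepsilon$. Each colour class then has diameter at most $1-\varepsilon$. So it suffices to colour the graph with at most $e^{n/7}$ colours.

For $y\in S$ and $U\subset S$, put
$$A(y,U)=\{y'-y:\ y'\in U\text{ is adjacent to }y\}.$$
This set is empty or admissible. For $\tau\in\mathcal T$, call $y$ *$\tau$-bad for $U$* if $A(y,U)\ne\emptyset$ and
$$\phi_{A(y,U)}(\tau\sqrt n)<-cn.$$
If $y$ is $\tau$-bad for $U$, then it is $\tau$-bad for every superset of $U$.

**Step 1: peeling ends after $L$ rounds.** Fix $\tau\in\mathcal T$. Define $U_0=S$ and
$$U_{k+1}=\{y\in U_k:\ y\text{ is }\tau\text{-bad for }U_k\}.$$
We claim that $U_L=\emptyset$. Suppose instead that $y_*\in U_L$. Let
$$\Omega=\{(y,k):\ 0\le k\le L,\ y\in U_k\},\qquad x(y,k)=y,$$
and define $T$ as follows.

- Let $k\ge1$. By (1), there is a function $\xi_{y,k}$ of $B$, with values in $A(y,U_{k-1})$, such that $\tau f(\xi_{y,k})-\frac{\tau^2}2Q(\xi_{y,k})>c$. Put $T((y,k),B)=(y+\xi_{y,k},\,k-1)$.
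- For $k=0$, put $T((y,0),B)=(y_*,L)$. This increment is deterministic, so it has $f=0$ and $Q\le1$.

This defines a finite Markov chain. Let $\omega$ have a stationary law for it, and let $\xi$ be the increment in Proposition 8. The second coordinate moves cyclically, so each of its values has probability $1/(L+1)$. Both $f(\xi)$ and $Q(\xi)$ are the averages over $\omega$ of their conditional values. Therefore
$$\tau f(\xi)-\frac{\tau^2}2Q(\xi)\ge c-\frac{c+\tau^2/2}{L+1}.$$

Every step with $k\ge1$ follows an edge. Hence $\eta=1-\|\xi\|^2\le6\varepsilon+1/(L+1)$. By Proposition 8,
$$\tau f(\xi)-\frac{\tau^2}2Q(\xi)\le\tau f(\xi)-\frac{3.506}2\,\tau^2f(\xi)^2+\frac32\tau^2\eta\le\frac1{7.012}+\frac32\tau^2\eta .$$
Since $\tau\le64$, these two estimates contradict (8). This proves the claim.

**Step 2: boundedly many classes.** For each $\tau\in\mathcal T$, the $L$ layers $U_k\setminus U_{k+1}$, $0\le k<L$, partition $S$. No point of a layer is $\tau$-bad for any subset of that layer.

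Take the common refinement of these partitions over all $\tau\in\mathcal T$. It has at most $M=L^{|\mathcal T|}$ classes, and $M$ is an absolute constant. If $U$ is a class and $y\in U$, then there is no $\tau\in\mathcal T$ for which $y$ is $\tau$-bad for $U$.

**Step 3: colouring a class.** For a class $U$ and $v\in\mathbb R^n$, let
$$I_v=\{y\in U:\ v\cdot y>v\cdot y'\text{ for every neighbour }y'\in U\text{ of }y\}.$$
This is an independent set. A point with no neighbour in $U$ lies in every $I_v$. For any other $y\in U$, Lemma 5 with $m=0$ gives
$$\mathbb P(y\in I_G)\ge q:=\tfrac34\exp\big(-(c+\delta)n-256\sqrt n\big).$$
By the union bound, $\lceil q^{-1}(1+\log|S|)\rceil$ independent samples of $I_G$ cover $U$ with positive probability.

Using separate colours for different classes, we colour the whole graph with at most
$$M\big\lceil q^{-1}(1+\log|S|)\big\rceil\le\exp\big((c+\delta)n+O(\sqrt n)\big)$$
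colours, where the implied constant is absolute. Since $c+\delta=1/7.01+10^{-4}<1/7$, this is at most $e^{n/7}$ for all large $n$. $\square$

We do not claim that the constants in Theorems 1–3 are optimal. The argument does not decide whether $b(n)$ grows exponentially.
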